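\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fs}{\mathfrak s}\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}
\newcommand{\W}{\mathcal W}\newcommand{\V}{\mathbb V}\newcommand{\LL}{\mathbb L}
\newcommand{\sH}{\mathsf H}\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\Ind}{Ind}
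\DeclareMathOperator{\Coind}{Coind}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\hgt}{ht}

\title[Ideals of affine $W$-algebras]{Ideals of Affine $W$-Algebras and the Defining Relations of Their Simple Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Drinfeld--Sokolov reduction is an isomorphism from the lattice of ideals of the affine vertex algebra $V^k(\g)$ to the lattice of all ideals of the $W$-algebra $\W^k(\g,f)$, for every simple $\g$, every nilpotent $f$ and every level satisfying an explicit nonresonance condition. For each $f$ the condition excludes only rational levels of bounded denominator. It holds at every admissible level at which the reduction of $L_k(\g)$ is nonzero. For principal $W$-algebras of types $A$, $D$, $E$ we also treat the resonant levels; with Feigin--Frenkel duality, this describes their ideals at every noncritical level.

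The isomorphism matches singular vectors and generators. Together with the recent determination of the maximal ideal of $V^k(\g)$, it gives the number and the conformal weights of the defining relations of all these simple $W$-algebras. They include all exceptional $W$-algebras and the $W_N$-algebras at every central charge.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and the problem}

Let $\g$ be a complex simple Lie algebra and let $k\in\C$. Throughout, $\kappa=k+h^\vee\ne0$. The simple affine vertex algebra is $L_k(\g)=V^k(\g)/N_k$, and a presentation of it amounts to a set of generators of the maximal ideal $N_k$.

At an admissible level one singular vector suffices \cite{KW88}. Arakawa and Moreau \cite{AM} conjectured generators at certain negative integral levels in types $D$ and $E$. Jin \cite{Jin} finished the proof of their conjecture by first finding the maximal ideal of the minimal $W$-algebra. Type $A$ is treated in \cite{TypeA}. Jiang, Song and Wu \cite{JSW} have now solved the problem for all $\g$ and $k$. With $\fu_\pm=\g\otimes t^{\pm1}\C[t^{\pm1}]$, they show that
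\begin{equation}\label{eq:JSW}
N_k/\fu_-N_k\cong L_\g(\mu_1)\oplus\dots\oplus L_\g(\mu_n)
\end{equation}
is a finite sum of finite-dimensional simple $\g$-modules, and they list the weights $\mu_i$ in every type \cite[Theorems 9.1--15.1]{JSW}.

The algebra $V^k(\g)$ is the case $f=0$ of the universal $W$-algebra $\W^k(\g,f)=H(V^k(\g))$. Here $H$ is Drinfeld--Sokolov reduction with respect to a nilpotent element $f$ \cite{KRW}. For $f\neq 0$, much less is known about ideals. Minimal $W$-algebras are accessible through \cite{A05}; see \cite{GK,Jin,LogD}. Simplicity of the reductions of simple modules is known in many cases at admissible levels \cite{A07,A11,AvE} and at irrational levels \cite{AF,CDN}.

When $H(L_k(\g))$ is simple, the maximal ideal of $\W^k(\g,f)$ is $H(N_k)$. This does not tell us how that ideal is generated, or what the other ideals are. We answer both questions. The comparison of ideals for finite $W$-algebras is due to Losev \cite{Los}.

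\subsection{Main result}

Normalize the invariant form by $(\theta|\theta)=2$, and identify the Cartan subalgebra $\mathfrak h$ with $\mathfrak h^*$. Choose an $\mathfrak{sl}_2$-triple $(e,2x,f)$ with $x\in\mathfrak h$ dominant, and let $\fl$ be the centralizer of $x$. Call $(f,k)$ \emph{nonresonant} if the following hold for every root $\beta$:
\begin{itemize}
\item[(N1)] $2mk/(\beta|\beta)\notin\Z$ for all integers $m$ with $0<m<\beta(x)$;
\item[(N2)] $\langle\rho-\kappa x,\beta^\vee\rangle\notin\Z_{<0}$ if $\beta(x)\in\Z_{>0}$.
\end{itemize}
For a dominant integral weight $\lambda$, let $\V_\lambda$ be the Weyl module of level $k$ and $\LL_\lambda$ its simple quotient. Put
\[
h_\lambda=\frac{(\lambda|\lambda+2\rho)}{2\kappa},\qquad d_\lambda=h_\lambda-\lambda(x).
\]
Let $X$ be a graded module over $\W=\W^k(\g,f)$. We write $\Sing X$ for the space of vectors killed by all modes that lower the conformal weight, and $\W_+X$ for the sum of the images of all modes that raise it.

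\begin{theorem}[Ideals of $W$-algebras]\label{thm:main}
Assume one of the following:
\begin{itemize}
\item[(A)] $(f,k)$ is nonresonant;
\item[(B)] $\g$ is simply laced, $f$ is principal, and $\kappa\notin\Q_{>1}$.
\end{itemize}
Then the following statements hold.
\begin{enumerate}
\item The map $I\mapsto H(I)$ is an isomorphism from the lattice of ideals of $V^k(\g)$ to the lattice of ideals of $\W^k(\g,f)$.
\item As $\LL_\lambda$ runs over the simple subquotients of $V^k(\g)$, the modules $H(\LL_\lambda)$ are simple and pairwise nonisomorphic. The lowest weight space $E_\lambda$ of $H(\LL_\lambda)$ has conformal weight $d_\lambda$ and dimension $\dim L_\fl(\lambda)$.
\item For every ideal $I$ of $V^k(\g)$,
\begin{align*}
\Sing H(I)&\cong\bigoplus_\lambda E_\lambda\otimes\Hom_{\hg}(\V_\lambda,I),\\
H(I)/\W_+H(I)&\cong\bigoplus_\lambda E_\lambda\otimes\Hom_\g\bigl(L_\g(\lambda),I/\fu_-I\bigr).
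\end{align*}
\end{enumerate}
In particular, with the weights $\mu_i$ of \eqref{eq:JSW}, the maximal ideal of $\W^k(\g,f)$ is generated by $n$ vectors, of conformal weights $d_{\mu_1},\dots,d_{\mu_n}$.
\end{theorem}

Let $r^\vee$ be the lacing number. Condition (A) holds unless $k$ is rational with denominator at most $r^\vee\theta(x)$. It holds at every admissible level with $H(L_k(\g))\neq0$, and no evenness assumption on $f$ is needed. For minimal $f$ it says that $k\notin\Z_{\ge0}$, so it covers the levels of \cite{Jin}. Feigin--Frenkel duality replaces $\kappa$ by $1/\kappa$ in the setting of (B), so (B) accounts for every principal $W$-algebra of type $A$, $D$ or $E$ at a noncritical level.

Some hypothesis is necessary: if $k\in\Z_{\ge0}$ and $f\ne0$, then $H(L_k(\g))=0$ and the map in (1) is not injective. We do not treat the resonant pairs with $f$ nonprincipal. Finitely many levels also remain for each principal $W$-algebra that is not simply laced.

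\subsection{Strategy of proof}

We reduce the theorem to three properties. The reduction of a Weyl module must be generated by its lowest weight space. The reduction of a dual Weyl module must be cogenerated by its lowest weight space. These spaces must be irreducible and distinct.

\smallskip\noindent\emph{Twisting.}
We localize at finitely many root vectors. This does not change the BRST cohomology, and it produces a module whose grading is bounded below. The use of Arkhipov's twisting functors \cite{Ark} to compare the two reductions of \cite{FKW} is due to Arakawa \cite{A04,A07}. Our analysis of the twisted complex adapts \cite{KW04,A11}.

\smallskip\noindent\emph{Nonresonant levels.}
Under (N1), twisting preserves submodule lattices, which gives the first two properties. Under (N2), the third follows from Skryabin's equivalence and the translation principle; compare \cite{AvE}.

\smallskip\noindent\emph{Resonant levels.}
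Here twisting creates new submodules. Generation follows instead from a Casimir inequality. For cogeneration we deform the level and compare two Shapovalov determinants. Each resonant wall contributes an error term, and we show that reduction kills all these terms. This is a numerical counterpart of Raskin's cleanness theorem for Whittaker averaging \cite{Ras}.

\subsection{Organization of the paper}

Section~\ref{sec:common} contains the constructions valid for all $f$ and $k$, and ends with the criterion just described. Sections~\ref{sec:A} and~\ref{sec:B} verify the criterion in cases (A) and (B). Section~\ref{sec:app} gives explicit presentations.

\section{Common framework}\label{sec:common}

We write $P\supset Q$ for the weight and root lattices, $P_+$ for the dominant integral weights and $W$ for the Weyl group. We put $u(m)=u\otimes t^m$. Let $\g=\bigoplus_{j\in\frac12\Z}\g_j$ be the grading by $\ad x$, and put
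\[
\fs=\bigoplus_{j\in\Z}\g_j,\qquad \fp=\bigoplus_{j\in\Z_{\le0}}\g_j,\qquad \fm=\bigoplus_{j\in\Z_{>0}}\g_j,\qquad \fm_\chi=\{u+(f|u):u\in\fm\}.
\]
For an $\fs$-module $E$, put $E_\chi=E/\fm_\chi E$.

\subsection{Ordinary modules and the BRST complex}

A $\hg$-module $M$ of level $k$ is \emph{ordinary} if the Sugawara operator $L_0$ is diagonalizable, with finite-dimensional eigenspaces and spectrum in some set $c+\Z_{\ge0}$. Let $\V_\lambda^\vee$ be the contragredient dual of $\V_\lambda$; its socle is $\LL_\lambda$. An ordinary module has two standard filtrations. In both, the summands are listed by increasing degree.
\begin{itemize}
\item[(F1)] If $M/\fu_-M=\bigoplus_iL_\g(\mu_i)$, then lifts of the summands generate an exhaustive increasing filtration. Its $i$th layer is a quotient of $\V_{\mu_i}$.
\item[(F2)] If $M^{\fu_+}=\bigoplus_iL_\g(\mu_i)$, then there is a decreasing filtration whose $i$th layer embeds in $\V_{\mu_i}^\vee$, and which is eventually zero in each degree. To construct it, map $M$ to $\V_{\mu_1}^\vee$ by projecting its lowest eigenspace, and repeat with the kernel.
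\end{itemize}

We recall the reduction from \cite{KRW} and \cite[Sections 1, 2 and 4]{KW04}. Let $F$ be the Fock space of the odd fields $\varphi_\alpha,\varphi^\alpha$, for roots with $\alpha(x)>0$, and the even fields $\Phi_\alpha$, for $\alpha(x)=\frac12$. Their conformal weights are $1-\alpha(x)$, $\alpha(x)$ and $\frac12$. Their cohomological degrees are $-1$, $1$ and $0$. A current $u\in\g_j$ has conformal weight $1-j$. For a smooth module $Y$ of level $k$, the complex $C(Y)=Y\otimes F$ has as differential $\sd$ the residue of
\[
\sum_\alpha\bigl(e_\alpha+(f|e_\alpha)+\Phi_\alpha\bigr)\varphi^\alpha-\frac12\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma\,\varphi_\gamma\varphi^\alpha\varphi^\beta ,
\]
where $\Phi_\alpha=0$ if $\alpha(x)\ne\frac12$. Its cohomology $H^\bullet(Y)$ is a $\W$-module. Let $J^u$ be the current $u$ plus its usual ghost bilinear. We use three facts.
\begin{itemize}
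\item[(K1)] We have $\sd\varphi_\alpha=J^{e_\alpha}+(f|e_\alpha)+\Phi_\alpha$. The modes of the $\varphi_\alpha$ and $\sd\varphi_\alpha$ span a Lie superalgebra.
\item[(K2)] Call $J^u$ ($u\in\g_{\le0}$), $\Phi_\alpha$ and $\varphi^\alpha$ the \emph{basic} fields. Their brackets are linear in the basic fields and the identity, and they generate a $\sd$-stable subalgebra. Let $\sd_1$ be the part of $\sd$ that is linear and free of derivatives. It kills the $\varphi^\alpha$. It maps the span of the $J^u$ and $\Phi_\alpha$ onto the span of the $\varphi^\alpha$, with kernel $\{J^a:a\in\g^f\}$.
\item[(K3)] The algebra $\W$ is strongly generated by homogeneous cocycles $W^a=J^a+\cdots$, $a\in\g^f$. The omitted terms are monomials in the even basic fields with at least two factors or at least one derivative.
\end{itemize}

A mode is \emph{raising}, \emph{lowering} or a \emph{zero mode} according to its effect on the conformal weight, which we also call the degree. A graded module is \emph{cogenerated} by its piece of degree $d$ if every nonzero homogeneous vector is sent to a nonzero vector of degree $d$ by some product of lowering modes.

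If $M$ is ordinary, then $H^n(M)=0$ for $n\ne0$ \cite{A15a}. So $H=H^0$ is exact on ordinary modules. It also commutes with directed unions.

\subsection{Modules of positive energy}

For $u\in\g_j$, the mode $u(m)$ has degree $-m-j$. The modes of degree zero give an action of $\fs$, by
\begin{equation}\label{eq:s-action}
u\longmapsto u(-j)-k(x|u)\qquad(u\in\g_j,\ j\in\Z).
\end{equation}
Let $\mathcal O^\fp$ be the parabolic category $\mathcal O$ of $(\fs,\fp)$. Let $\mathcal P$ be the category of level $k$ modules with a compatible grading by some set $c+\frac12\Z_{\ge0}$, all of whose pieces lie in $\mathcal O^\fp$. For $E\in\mathcal O^\fp$, the graded modules $\Ind E$ and $\Coind E$ induced and coinduced from the lowest piece $E$ lie in $\mathcal P$.

Put
\[
\Pi=\{(\beta,m):\beta\text{ a root},\ m\in\Z,\ 0<m<\beta(x)\},\qquad \ell=|\Pi|,\qquad c_0=\sum_{(\beta,m)\in\Pi}(\beta(x)-m).
\]
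The lowest piece $F_0$ of $F$ has degree $-c_0$. It is obtained from the vacuum by applying all $(\varphi_\beta)_{(-m)}$ with $(\beta,m)\in\Pi$, and then any product of zero modes of the $\varphi_\alpha$. The raising modes generate $F$ freely from $F_0$. For $Y\in\mathcal P$ we grade $C(Y)$ so that $F_0$ contributes degree zero.

If $E$ is the lowest piece of $Y$, then the lowest piece of $C(Y)$ is $C_0=E\otimes F_0$. Only zero modes contribute to $\sd$ on $C_0$. Hence $C_0$ is the Chevalley complex for the homology of $\fm$ with coefficients in $E$, twisted by the character $(f|\cdot)$, and $H_i$ sits in cohomological degree $-\ell-i$. The element $f$ is even in $\fs$. By Lynch's theorem (\cite{Lyn}; see also \cite{A11}), this homology vanishes for $i>0$ and $E\in\mathcal O^\fp$. Therefore $H^\bullet(C_0)=E_\chi$, placed in degree $-\ell$.

\begin{lemma}\label{lem:free}
Let $E\in\mathcal O^\fp$. Then $H^\bullet(\Ind E)$ and $H^\bullet(\Coind E)$ are concentrated in cohomological degree $-\ell$. The first has a basis of ordered monomials in the raising modes of the $W^a$, applied to a basis of $E_\chi$. The second is cogenerated by $E_\chi$.
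\end{lemma}

\begin{proof}
Filter $C(\Ind E)$ by the number of raising current modes. On the associated graded space, a raising mode of $J^u$ or $\sd\varphi_\alpha$ acts as the corresponding mode of $u$ or $e_\alpha$. So $C(\Ind E)$ is freely spanned over $C_0$ by ordered monomials in the raising modes of $\varphi_\alpha$, of $\sd\varphi_\alpha$ and of the basic fields. By (K1) and (K2) we get an isomorphism of complexes
\[
C(\Ind E)\cong U(\mathfrak c)\otimes C^-.
\]
Here $\mathfrak c$ is spanned by the raising modes of the $\varphi_\alpha$ and $\sd\varphi_\alpha$, and $C^-$ is generated from $C_0$ by the basic fields. The complex $\mathfrak c$ is acyclic, so $U(\mathfrak c)$ has cohomology $\C$.

Give a basic field of conformal weight $\Delta$ the order $\Delta-\frac12\ge0$. Filter $C^-$ by the total order of the raising modes applied to $C_0$. This filtration is finite in each degree. By (K2), any mode of a basic field increases the filtration by at most the order of that field. A monomial of conformal weight $\Delta$ with $r$ factors and $s$ derivatives has order $\Delta-r/2-s$.

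It follows that the associated graded complex is $S\otimes C_0$, with differential $\sd_1\otimes1+1\otimes\sd$. Here $S$ is the free supercommutative algebra on the raising modes of the basic fields. By (K2), its cohomology is the tensor product of $H^\bullet(C_0)$ with the polynomial algebra on the raising modes of the $J^a$, $a\in\g^f$. This lies in a single cohomological degree, so the spectral sequence degenerates. By (K3), the modes of $W^a$ lift those of $J^a$. This proves the statements about $\Ind E$.

The degreewise linear dual of $C(\Coind E)$ is a right module, freely generated from $C_0^*$ by the lowering modes. The same argument applies to it, with raising and lowering interchanged. It shows that the dual of $H^\bullet(\Coind E)$ is generated from $(E_\chi)^*$ by the lowering modes of the $W^a$, which is the remaining statement.
\end{proof}

\begin{proposition}\label{prop:exact}
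For $Y\in\mathcal P$ we have $H^n(Y)=0$ unless $n=-\ell$. Hence $\sH=H^{-\ell}$ is exact on $\mathcal P$. Moreover $\ch\sH(Y)=\mathsf e(\ch Y)$ for a linear map $\mathsf e$ on characters.
\end{proposition}

\begin{proof}
Fix a degree $d$, and use descending induction on the lowest degree of $Y$. If that degree exceeds $d$, then $C(Y)_d=0$. Let $E$ be the lowest piece of $Y$. The kernel and cokernel of $\Ind E\to Y$ begin in higher degree. By induction and Lemma~\ref{lem:free}, $H^n(Y)_d=0$ for $n\ne-\ell,-\ell-1$. The map $Y\to\Coind E$ gives the same vanishing for $n\ne-\ell,-\ell+1$. Finally, the Euler characteristic of $C(Y)_d$ is a fixed linear combination of the numbers $\dim(Y_c)_\chi$, and these depend linearly on $\ch Y$.
\end{proof}

Let $\mathcal U$ be the endomorphism algebra of the right module $U(\fs)/\fm_\chi U(\fs)$. This is the finite $W$-algebra of $(\fs,f)$. It acts on each $E_\chi$, and it contains the center of $U(\fs)$. For the Kazhdan filtration, $\operatorname{gr}\mathcal U$ is the ring of functions on the Slodowy slice, on which $\fs^f$ gives linear coordinates \cite{Pre,GG}.

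\begin{lemma}\label{lem:zero}
Let $E$ be the lowest piece of $Y\in\mathcal P$. The zero modes of the $W^a$, $a\in\fs^f$, act on $E_\chi$ through elements of $\mathcal U$. These elements do not depend on $Y$, and they generate $\mathcal U$.
\end{lemma}

\begin{proof}
Move all lowering modes to the right. The zero mode of $W^a$ then acts on $C_0$ as a polynomial in the zero modes of the $J^u$, $u\in\fp$. On the component $C_0^{-\ell}\cong E$, the zero mode of $J^u$ acts as $u$ plus a scalar. So the zero mode of $W^a$ acts there by a universal element $P_a\in U(\fp)$.

Give $u\in\g_{-j}$ the Kazhdan degree $1+j$. Derivatives and reordering lower this degree. By (K3), the symbol of $P_a$ is therefore $a$ plus products of at least two elements of $\fp$.

The zero mode commutes with $\sd$ on $C(\Ind E)$ for every $\fs$-module $E$. Taking $E=U(\fs)$ gives $P_a\fm_\chi\subset\fm_\chi U(\fs)$, so $P_a$ defines an element of $\mathcal U$. The symbols of these elements generate $\operatorname{gr}\mathcal U$.
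\end{proof}

\subsection{Twisting}

Choose a small generic dominant real $\eta\in\mathfrak h$. The ray $\eta+tx$, $t\geq0$, meets the hyperplanes $\beta=m$, $(\beta,m)\in\Pi$, at distinct times $t_1<\dots<t_\ell$. It meets no other affine root hyperplane before $t_\ell$. Number the pairs $(\beta_i,m_i)$ in this order, and put
\[
a_i=e_{\beta_i}(-m_i),\qquad b_i=e_{-\beta_i}(m_i),\qquad \gamma_i=-\beta_i+m_i\delta .
\]
Normalize so that $(b_i,\gamma_i^\vee,a_i)$ is an $\mathfrak{sl}_2$-triple. Let $s_i$ be the reflection in $\gamma_i$.

Put $t_0=0$. Let $\fn_i$ be spanned by $\mathfrak h\otimes t\C[t]$ and by the $e_\alpha(n)$ for which $\alpha+n$ is positive on the ray just after time $t_i$. Then $\fn_0$ is the standard positive subalgebra of $\hg$, and
\[
\fn_{i-1}=\C b_i\oplus\mathfrak r_i,\qquad \fn_i=\C a_i\oplus\mathfrak r_i,
\]
with $\mathfrak r_i$ stable under $\ad a_i$ and $\ad b_i$. The algebra $\fn_\ell$ consists of all lowering modes, together with the nilradical of a Borel subalgebra of $\fs$ contained in $\fp$.

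If $a=a_i$ acts injectively on a module $Z$, let $Z_a$ be the Ore localization and put $T_iZ=Z_a/Z$. We shall use the finite expansion
\begin{equation}\label{eq:ore}
ua^r=\sum_{n\ge0}\binom rn a^{r-n}(-\ad a)^n(u)\qquad(u\in\hg,\ r\in\Z).
\end{equation}

\begin{lemma}\label{lem:twist}
If $Z$ is smooth, so is $T_iZ$, and $H^n(Z)\cong H^{n-1}(T_iZ)$ as $\W$-modules.
\end{lemma}

\begin{proof}
Smoothness of $Z_a$ follows from \eqref{eq:ore}. Since $\beta_i(x)>1$, (K1) gives $[\sd,(\varphi_{\beta_i})_{(-m_i)}]=a+\nu$, where $\nu$ acts only on $F$. The operator $\nu$ lowers the degree, so it is locally nilpotent. Thus the null-homotopic operator $a+\nu$ is invertible on $C(Z_a)$, and $H^\bullet(Z_a)=0$. Now use the long exact sequence.
\end{proof}

Put $\hat\rho_0=\hat\rho$ and $\hat\rho_i=s_i\hat\rho_{i-1}=\hat\rho_{i-1}-\gamma_i$. Let $[\xi]_i$ be the character of the Verma module for $\fn_i$ with highest weight $\xi-\hat\rho_i$. On characters, put
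\[
\tau_i(\psi)=\bigl((1-e^{-\gamma_i})\psi\bigr)\sum_{n\ge1}e^{n\gamma_i}.
\]
This is defined when $(1-e^{-\gamma_i})\psi$ has finite support on each $\gamma_i$-string. The product formula for Verma characters gives
\begin{equation}\label{eq:tau}
\tau_i[\xi]_{i-1}=[\xi]_i,\qquad s_i[\xi]_{i-1}=[s_i\xi]_i .
\end{equation}
Let $\xi_\lambda$ be the highest weight of $\V_\lambda$ plus $\hat\rho$. For $\xi$ conjugate to some $\xi_\lambda$ under the affine Weyl group, with finite part $\bar\xi$, put
\[
d(\xi)=\frac{|\bar\xi-\kappa x|^2-|\rho-\kappa x|^2}{2\kappa}.
\]
This is the value of $L_0-x(0)$ on the weight $\xi-\hat\rho$. In particular $d(\xi_\lambda)=d_\lambda$.

Let $\rho_\fs$ be the half sum of positive roots for the Borel subalgebra of $\fs$ above. Let $M_\lambda\in\mathcal O^\fp$ be the parabolic Verma module of highest weight $\lambda+\rho-\kappa x-\rho_\fs$. It is free over $U(\fm)$ of rank $\dim L_\fl(\lambda)$.

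\begin{proposition}\label{prop:twist}
Let $Z_0$ be $\V_\lambda$ or $\V_\lambda^\vee$, and suppose that $Z_i=T_iZ_{i-1}$ is defined for all $i\le\ell$. This is always so for $Z_0=\V_\lambda$. Then
\begin{equation}\label{eq:char}
\ch Z_i=\sum_{w\in W}\sgn(w)[w\xi_\lambda]_i .
\end{equation}
Graded by $L_0-x(0)-c_0$, the module $Z_\ell$ lies in $\mathcal P$, and $H(Z_0)\cong\sH(Z_\ell)$ as graded modules. The lowest piece of $Z_\ell$ has degree $d_\lambda$ and has the character of $M_\lambda$.
\end{proposition}

\begin{proof}
For $i<j$, the bracket $[a_i,a_j]$ is a multiple of some $a_n$ with $i<n<j$, or zero. So $\mathfrak a_{i+1}$ is an ideal in $\mathfrak a_i=\operatorname{span}(a_i,\dots,a_\ell)$. If $Z_{i-1}$ is free over $U(\mathfrak a_i)$, then $Z_i$ is defined, and it is free over $U(\mathfrak a_{i+1})$ by the PBW theorem. The Weyl module is free over $U(\mathfrak a_1)$, which proves the first claim.

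Formula \eqref{eq:char} for $i=0$ is Weyl's formula. If it holds for $i-1$, then the weights of $Z_{i-1}$ are bounded above on $\gamma_i$-strings, so $Z_{i-1}$ is free over $\C[a_i]$. Hence $\ch Z_i=\tau_i\ch Z_{i-1}$, and \eqref{eq:tau} applies.

The highest weight of $[\xi]_\ell$ has degree $d(\xi)$. By \eqref{eq:s-action}, its $\fs$-weight is $\bar\xi-\rho-\sum_i\beta_i-kx$. We have
\[
\sum_i\beta_i+\rho-\rho_\fs=\sum_{\beta(x)>0}\beta(x)\beta=h^\vee x,
\]
so this weight equals $\bar\xi-\kappa x-\rho_\fs$.

By \eqref{eq:char}, the character of each piece of $Z_\ell$ is a finite integral combination of characters of parabolic Verma modules. So each piece has finite length and a character invariant under the Weyl group $W_\fl$, and it lies in $\mathcal O^\fp$. The degree $d(w\xi_\lambda)$ is lowest exactly for $w\in W_\fl$, which gives the lowest piece. Lemma~\ref{lem:twist} gives the isomorphism.
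\end{proof}

From now on, $E_\lambda$ denotes the lowest piece of $H(\V_\lambda)$. It has degree $d_\lambda$ and dimension $\dim L_\fl(\lambda)$.

If $h_\mu$ runs through an infinite subset of $c+\Z_{\ge0}$, then $d_\mu\to\infty$, since $h_\mu$ is quadratic in $\mu$. So for an ordinary $M$, only finitely many simple subquotients contribute to $H(M)$ below any given degree. Consequently $H(M)$ is bounded below, with finite-dimensional pieces. The filtrations (F1) and (F2) induce filtrations of $H(M)$ that are finite in each degree. Finally,
\begin{equation}\label{eq:EP}
\ch M=\sum_\mu c_\mu\ch\V_\mu\quad\Longrightarrow\quad\ch H(M)=\sum_\mu c_\mu\ch H(\V_\mu).
\end{equation}

\subsection{The lattice principle}

A \emph{class} is an equivalence class in $P_+$ for the relation ``$\lambda-\mu\in Q$ and $h_\lambda-h_\mu\in\Z$''. The highest weights of all simple subquotients of $\V_\lambda$ lie in the class of $\lambda$.

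\begin{theorem}[Lattice principle]\label{thm:principle}
Let $\mathcal S$ be a subset of a class. Let $\mathcal K$ be the category of ordinary modules whose simple subquotients have highest weights in $\mathcal S$. Suppose that for each $\lambda\in\mathcal S$ we have $\V_\lambda\in\mathcal K$, and:
\begin{itemize}
\item[(C1)] $H(\V_\lambda)$ is generated by $E_\lambda$;
\item[(C2)] $H(\V_\lambda^\vee)$ is cogenerated by its piece of degree $d_\lambda$;
\item[(C3)] $E_\lambda$ is irreducible under the zero modes, and $E_\lambda\not\cong E_\mu$ for $\mu\in\mathcal S\setminus\{\lambda\}$.
\end{itemize}
Then for every $M\in\mathcal K$, the map $M'\mapsto H(M')$ is an isomorphism between the submodule lattices of $M$ and $H(M)$. The lowest piece of $H(\LL_\lambda)$ is $E_\lambda$, and both formulas of Theorem~\ref{thm:main}(3) hold with $M$ in place of $I$.
\end{theorem}

\begin{proof}
\emph{Lowest pieces.} Let $N$ be the maximal submodule of $\V_\lambda$, and suppose that $H(N)$ meets $E_\lambda$. Some layer $N'$ of the filtration (F1) of $N$ then has $H(N')_{d_\lambda}\ne0$. This layer is a quotient of some $\V_\mu$ with $\mu\ne\lambda$. Since $H(N')$ is a subquotient of $H(\V_\lambda)$, its lowest piece is $E_\lambda$. By (C1), its lowest piece is also $E_\mu$. This contradicts (C3).

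So $E_\lambda$ survives in $H(\LL_\lambda)$. By \eqref{eq:EP}, it maps isomorphically onto the lowest piece of $H(\V_\lambda^\vee)$. In particular $H$ kills no nonzero object of $\mathcal K$. By exactness, $M'\mapsto H(M')$ is an injective map of lattices.

\emph{Singular vectors.} Consider the evaluation map
\[
\bigoplus_\lambda E_\lambda\otimes\Hom_{\hg}(\V_\lambda,M)\longrightarrow\Sing H(M).
\]
By (C3), a nonzero kernel would contain some $E_\lambda\otimes\phi$ with $\phi\ne0$. The first step excludes this.

The functor $\Sing$ is left exact. Apply it to the filtration (F2). By (C2),
\[
\dim\Sing H(M)_d\le\sum_{i:\,d_{\mu_i}=d}\dim E_{\mu_i}.
\]
The right side is the dimension of the source in degree $d$. So evaluation is bijective.

\emph{Surjectivity on lattices.} Let $X\subset H(M)$ be a submodule. It is graded, because $\W$ is conformal. Let $M'$ be the largest submodule of $M$ with $H(M')\subset X$. Replacing $M$ by $M/M'$, we may assume $M'=0$. If $X\ne0$, its lowest piece consists of singular vectors and is stable under the zero modes. So it contains some $E_\lambda\otimes\phi$ with $\phi\ne0$. By (C1), $H(\operatorname{im}\phi)\subset X$, a contradiction. Hence $X=0$.

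\emph{Generators.} Let $M/\fu_-M=\bigoplus_iL_\g(\mu_i)$. The functor $X\mapsto X/\W_+X$ is right exact. By (F1) and (C1),
\[
\dim\bigl(H(M)/\W_+H(M)\bigr)_d\le\sum_{i:\,d_{\mu_i}=d}\dim E_{\mu_i}.
\]
The projections onto the summands define a map $M\to\bigoplus_{i:\,d_{\mu_i}=d}\V_{\mu_i}^\vee$. The reduction of the target begins in degree $d$, so we obtain a map
\[
\bigl(H(M)/\W_+H(M)\bigr)_d\longrightarrow\bigoplus_{i:\,d_{\mu_i}=d}E_{\mu_i}.
\]
For each $\mu$, the image of $M$ in $\bigoplus_{i:\,\mu_i=\mu}\V_\mu^\vee$ contains the socle. So the displayed map surjects onto each isotypic component. By (C3) it is surjective, and by the dimension bound it is bijective.
\end{proof}

The ideals of a conformal vertex algebra are the submodules of its adjoint module, and $V^k(\g)=\V_0$. To prove Theorem~\ref{thm:main}, it is therefore enough to verify (C1)--(C3) on a suitable set $\mathcal S$ containing $0$. For the last sentence of that theorem, lift one nonzero vector from each irreducible summand $E_{\mu_i}$ of $H(N_k)/\W_+H(N_k)$.

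\section{Nonresonant levels}\label{sec:A}

In this section $(f,k)$ is nonresonant, and $\mathcal S$ is any class.

\subsection{Generation and cogeneration}

\begin{lemma}\label{lem:lattice}
Let $Z$ be a weight module of level k with $\mathfrak h$-weights in $P$, on which $b_i$ is locally nilpotent. Then $a_i$ is injective on $Z$, and $Z'\mapsto T_iZ'$ is a bijection between the submodules of $Z$ and those of $T_iZ$. If $Z$ is generated by an $\fn_{i-1}$-highest weight vector $v$, then $T_iZ$ is generated by the $\fn_i$-highest weight vector $a_i^{-1}v$.
\end{lemma}

\begin{proof}
Drop the index $i$. By (N1), no eigenvalue of $\gamma^\vee$ is an integer. So $Z$ is a direct sum of simple Verma modules for $\mathfrak{sl}_2$:
\[
Z=\bigoplus_{n\ge0}a^nS,\qquad TZ=\bigoplus_{n\ge1}a^{-n}S,\qquad S=\ker b.
\]
If $s\in S$ has weight $\mu$, then $ba^{-n}s=-n(\mu+n+1)a^{-n-1}s$, and the coefficient is nonzero. Thus the $\mathfrak{sl}_2$-submodules of $Z$ and of $TZ$ are both indexed by the $\gamma^\vee$-stable subspaces $S'\subset S$. This proves injectivity.

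Let $Y=\bigoplus_{n\geq1}a^{-n}S'$ be a $\hg$-submodule of $TZ$. Then
\[
Z':=\bigoplus_{n\ge0}a^nS'=\{z\in Z: a^{-n}z+Z\in Y\text{ for all }n\ge1\}.
\]
For $u\in\hg$, the element $a^{-n}u$ is a finite sum of terms $u'a^{-n'}$ with $u'\in\hg$ and $n'\ge n$. So $Z'$ is a $\hg$-submodule, and $TZ'=Y$.

Finally, $a$ kills the class of $a^{-1}v$, and so does $\mathfrak r_i$, by \eqref{eq:ore}. The submodule generated by this class has $v\in S'$, so it is all of $TZ$.
\end{proof}

By \eqref{eq:char} and induction on $i$, the lemma applies at each step to both $\V_\lambda$ and $\V_\lambda^\vee$.

For $Z_0=\V_\lambda$, the module $Z_\ell$ is generated by a highest weight vector in its lowest piece. It is therefore a quotient of $\Ind M_\lambda$, with lowest piece $M_\lambda$. Lemma~\ref{lem:free} and Proposition~\ref{prop:exact} give (C1), together with $E_\lambda=(M_\lambda)_\chi$.

For $Z_0=\V_\lambda^\vee$, every nonzero submodule of $Z_\ell$ contains the twist of $\LL_\lambda$, and so meets the lowest piece $E$. Hence $Z_\ell$ embeds in $\Coind E$, and (C2) follows.

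\subsection{The lowest weight spaces}

Put $\nu_\lambda=\lambda+\rho-\kappa x$. This is the infinitesimal character of $M_\lambda$. By (N2),
\begin{equation}\label{eq:dom}
\langle\nu_\lambda,\beta^\vee\rangle\notin\Z_{<0}\quad\text{for every root $\beta$ of $\fs$ that is positive in $\g$.}
\end{equation}

\begin{lemma}\label{lem:irr}
The $\mathcal U$-module $(M_\lambda)_\chi$ is simple.
\end{lemma}

\begin{proof}
For $E\in\mathcal O^\fp$, let $\Gamma(E)$ be the submodule of the full dual $E^*$ on which $\fm_\chi$ acts locally nilpotently. Its space of $\fm_\chi$-invariants is $(E_\chi)^*$. By Skryabin's equivalence \cite[Appendix]{Pre}, $E_\chi$ is simple if and only if $\Gamma(E)$ is simple. The functor $\Gamma$ is compatible with tensoring by finite-dimensional modules, on which $\fm$ acts nilpotently, and with projection to central characters. It therefore intertwines each translation functor with the dual translation functor.

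Let $\lambda_0$ be the sum of the fundamental weights of $\g$ for the simple roots outside $\fl$. Then $(M_{\lambda_0})_\chi$ is one-dimensional, so $\Gamma(M_{\lambda_0})$ is simple. The weight $\nu_{\lambda_0}$ is regular for $\fs$. By \eqref{eq:dom}, $\nu_\lambda$ lies in the closure of its integral chamber.

Translation from $\nu_{\lambda_0}$ to $\nu_\lambda$ is exact and sends Verma modules to the corresponding Verma modules \cite[7.6]{Hum}. So it sends $M_{\lambda_0}$ to $M_\lambda$. Translation from a regular weight into the closure of its chamber sends every simple module to a simple module or to zero \cite{BB,BG}. Since $\Gamma(M_\lambda)\ne0$, it is simple.
\end{proof}

\begin{lemma}\label{lem:sep}
If $\lambda,\mu\in\mathcal S$ and $E_\lambda\cong E_\mu$, then $\lambda=\mu$.
\end{lemma}

\begin{proof}
We have $d_\lambda=d_\mu$, so $(\lambda-\mu)(x)\in\Z$. By Lemma~\ref{lem:zero}, $\nu_\lambda$ and $\nu_\mu$ are conjugate under the Weyl group of $\fs$. Thus $\lambda-\mu$ lies in the linear span of the root lattice $Q_\fs$ of $\fs$, and it is a torsion element of $Q/Q_\fs$.

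Move $x$ into the fundamental alcove. The simple affine roots that vanish there give a basis of $Q_\fs$. Since all roots take values in $\frac12\Z$ on $x$, the remaining nodes are one node of mark $1$, two nodes of mark $1$, or one node of mark $2$. Correspondingly, $Q/Q_\fs$ is $0$, $\Z$ or $\Z/2$. In the last case the generator is a root with a nonintegral value on $x$. So in all cases $\lambda-\mu\in Q_\fs$.

It follows that $\nu_\lambda$ and $\nu_\mu$ are conjugate under their integral Weyl group. An orbit of that group contains only one weight satisfying \eqref{eq:dom} \cite[3.4--3.5]{Hum}.
\end{proof}

Lemmas~\ref{lem:zero}, \ref{lem:irr} and~\ref{lem:sep} give (C3). This proves Theorem~\ref{thm:main} in case (A).

\section{Principal $W$-algebras of types $A$, $D$, $E$}\label{sec:B}

Now $\g$ is simply laced and $f$ is principal. Then $x=\rho$ and $\fs=\g$, the algebra $\fp$ is a Borel subalgebra, and $\dim E_\lambda=1$. By case (A) we may assume $k\in\Q$.

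\subsection{A Casimir inequality}

\begin{proposition}\label{prop:casimir}
If $0<\kappa<1$, then \textup{(C1)} and \textup{(C3)} hold for all $\lambda\in P_+$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:zero} and Proposition~\ref{prop:twist}, the center $Z(\g)$ acts on $E_\lambda$ with infinitesimal character $\lambda+(1-\kappa)\rho$. These weights are dominant and distinct, which gives (C3).

For (C1) we use two known facts. First, Zhu's algebra of $\W$ is $Z(\g)$. The vacuum has infinitesimal character $\nu_0=(1-\kappa)\rho$, and the conformal vector takes the value $(|\nu|^2-|\nu_0|^2)/2\kappa$ at the infinitesimal character $\nu$ \cite{A07}. Second, the Frenkel--Zhu bimodule $B$ of $H(\V_\lambda)$ is the finite BRST reduction of the bimodule of $\V_\lambda$ \cite[Theorem 8.1]{A15b}. The latter bimodule is $L_\g(\lambda)\otimes U(\g)$ \cite{FZ}.

Kostant's polynomial identity \cite{Kos} between the left and right actions of $Z(\g)$ on $L_\g(\lambda)\otimes U(\g)$ therefore holds on $B$. Consider a quotient of $B$ on which $Z(\g)$ acts from the right through $\nu_0$. On it, every eigenvalue of the left action of the conformal vector has the form
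\[
\frac{|\mu+\nu_0|^2-|\nu_0|^2}{2\kappa},\qquad\mu\text{ a weight of }L_\g(\lambda).
\]
(Replacing $L_\g(\lambda)$ by its dual does not change this set.) Since $\nu_0$ is dominant and $\kappa>0$, all these numbers are at most $d_\lambda$.

Let $X$ be a nonzero quotient of $H(\V_\lambda)$, with lowest degree $d$. For $u\in\W$ of weight $\Delta>0$, the relations of $B$, the left action and the right action are given respectively by
\[
\sum_{i\ge0}\binom\Delta iu_{(i-2)}v,\qquad\sum_{i\ge0}\binom\Delta iu_{(i-1)}v,\qquad\sum_{i\ge0}\binom{\Delta-1}iu_{(i-1)}v.
\]
All modes here are raising, except for the zero mode in the middle sum. So projection to $X_d$ makes $X_d$ a quotient of $B$. The left action on it is by zero modes, and the right action is through $\nu_0$. Hence $d\le d_\lambda$. The quotient of $H(\V_\lambda)$ by the submodule generated by $E_\lambda$ must therefore be zero.
\end{proof}

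\subsection{Determinants across a wall}

Let $R=\C[[\epsilon]]$, with fraction field $K$. In this subsection we work at level $k+\epsilon$, and we label weights and degrees by their values at $\epsilon=0$. Let $Z_0$ be the Weyl module over $R$ of highest weight $\lambda$, and let $Z_i=T_iZ_{i-1}$. The proof of Proposition~\ref{prop:twist} shows that the weight spaces of $Z_i$ are free of finite rank, with character \eqref{eq:char}. It also shows that $Z_i/\epsilon Z_i$ is the corresponding twist of $\V_\lambda$.

Suppose $Z_i$ carries a nondegenerate $K$-valued contravariant form. Put
\[
D(Z_i)=\sum_\zeta\operatorname{ord}_\epsilon(\det\nolimits_\zeta)\,e^\zeta,
\]
where $\det_\zeta$ is the Gram determinant of an $R$-basis of the weight space $\zeta$. On $Z_0$ we use the Shapovalov form.

\begin{lemma}\label{lem:det}
A form on $Z_{i-1}$ induces one on $Z_i$, and
\[
D(Z_i)=\begin{cases}\tau_iD(Z_{i-1})-s_i\ch Z_{i-1},&m_ik\in\Z,\\ \tau_iD(Z_{i-1}),&m_ik\notin\Z.\end{cases}
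\]
\end{lemma}

\begin{proof}
Write $Z=Z_{i-1}$ and drop the index $i$. We may assume that the anti-involution $u\mapsto u^{\mathsf t}$ exchanges $a$ and $b$. The eigenvalues of $\gamma^\vee$ have the form $\mu=\mu_0+m\epsilon$ with $\mu_0\in mk+\Z$, so none is an integer. Hence $K\otimes Z=\bigoplus_{n\ge0}a^nS$, an orthogonal sum, with $S=\ker b$.

Define $g_n(\mu)$ for $n\in\Z$ by $g_0=1$ and $g_{n+1}=(\mu-n)g_n$. For $s,s'\in S$ of weight $\mu$ we have $(a^ns,a^ns')=n!\,g_n(\mu)(s,s')$. On $K\otimes TZ$, declare the spaces $a^{-n}S$ orthogonal, and put
\[
(a^{-n}s,a^{-n}s')=\frac{(-1)^{n-1}}{(n-1)!}\,g_{-n}(\mu)(s,s')\qquad(n\ge1).
\]

\emph{Contravariance.} We interpolate in the exponent of $a$, as in Mathieu's twisted localization \cite{Mat}. Fix weight vectors $v,v'\in Z$, a weight vector $u\in\hg$ and an integer $N\ge1$. For large integers $r$, expand
\[
(ua^rv,a^rv')=(a^rv,u^{\mathsf t}a^rv')
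\]
using \eqref{eq:ore} and the decomposition above. Each side becomes a finite sum of terms $p(r)\,(r+n)!\,g_{r+n}(\mu)$ with $p\in K[r]$. All the $\mu$ that occur lie in one coset $\mu'+\Z$.

Divide by $(r+n_0)!\,g_r(\mu')$, where $n_0$ exceeds $N$ and all the $n$ that occur. The result is an identity of rational functions of $r$. The ratios of the $g$'s are regular at all integers. The residue of $(r+n)!/(r+n_0)!$ at $r=-N$ is zero if $n\ge N$. If $n<N$, it equals
\[
\frac{(-1)^{N-n-1}}{(N-n-1)!\,(n_0-N)!}.
\]
Taking residues at $r=-N$ therefore gives contravariance for the pair $a^{-N}v$, $a^{-N}v'$. Every pair of weight vectors of $TZ$ has this form.

\emph{The determinant.} Each $\gamma$-string of $Z$ is a free $R[a]$-module of finite rank. Choose a basis of weight vectors, and replace each basis vector by its component in $S$. This changes the basis of each weight space of $Z$, and of $TZ$, by a unitriangular matrix over $K$. The Gram determinants on $S$ contribute equally to $D(TZ)$ and to $\tau D(Z)$. So it is enough to treat one Verma module for $\mathfrak{sl}_2$, with $(s,s)=1$.

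If $\mu_0\notin\Z$, all $g_n(\mu)$ are units, and both sides vanish.

If $\mu_0\in\Z_{\ge0}$, then $g_n(\mu)$ has order $1$ for $n>\mu_0$ and order $0$ otherwise. So $D(Z)$ is the Verma character of highest weight $-\mu_0-2$. Hence $\tau D(Z)=s_i\ch Z$, while $D(TZ)=0$.

If $\mu_0\in\Z_{<0}$, then $g_n(\mu)$ has order $-1$ for $n\le\mu_0$ and order $0$ otherwise. So $D(Z)=0$ and $D(TZ)=-s_i\ch Z$.
\end{proof}

Let $Z_i^\vee\subset K\otimes Z_i$ be the lattice dual to $Z_i$. Its reduction modulo $\epsilon$ is the contragredient dual of $Z_i/\epsilon Z_i$. For a torsion $R$-module, $\ch$ records lengths.

\begin{proposition}\label{prop:det}
We have $\mathsf e\bigl(D(Z_\ell)\bigr)=\ch H(Z_0^\vee/Z_0)$.
\end{proposition}

\begin{proof}
The module $Z_0^\vee/Z_0$ has an exhaustive filtration whose layers are ordinary modules of level $k$. Its character is $D(Z_0)$. Write $D(Z_0)=\sum_\mu c_\mu\ch\V_\mu$. By Lemma~\ref{lem:det}, \eqref{eq:tau} and \eqref{eq:char},
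\begin{equation}\label{eq:D}
D(Z_\ell)=\sum_\mu c_\mu\sum_{w\in W}\sgn(w)[w\xi_\mu]_\ell-\sum_{i:\,m_ik\in\Z}\ \sum_{w\in W}\sgn(w)[s_iw\xi_\lambda]_\ell .
\end{equation}
The $\tau_i$ may be applied term by term. Indeed, if infinitely many $\mu$ occur, then $h_\mu$ tends to $+\infty$ quadratically, so only finitely many terms meet any given $\gamma_i$-string.

By Proposition~\ref{prop:twist} and \eqref{eq:EP}, $\mathsf e$ sends the first sum in \eqref{eq:D} to $\ch H(Z_0^\vee/Z_0)$. It remains to show that $\mathsf e$ kills the second sum.

By Lemma~\ref{lem:free}, with $z$ recording the degree,
\[
\mathsf e\bigl([\xi]_\ell\bigr)=z^{d(\xi)}\prod_{n\ge1}(1-z^n)^{-\operatorname{rank}\g}.
\]
Fix $(\beta,m)=(\beta_i,m_i)$. The finite part of $s_i\xi$ is $s_\beta\bar\xi+m\kappa\beta$, and
\[
|s_\beta\bar\xi+m\kappa\beta-\kappa\rho|=|\bar\xi-\kappa\rho'|,\qquad\rho'=\rho-(\hgt\beta-m)\beta\in P.
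\]
Since $0<m<\hgt\beta$, we have
\[
|\rho'|^2=|\rho|^2-2m(\hgt\beta-m)<|\rho|^2 .
\]
A regular integral weight has length at least $|\rho|$. So $\rho'$ is fixed by a reflection, and
\[
\sum_{w\in W}\sgn(w)\,z^{|w(\lambda+\rho)-\kappa\rho'|^2/2\kappa}=0 .\qedhere
\]
\end{proof}

\subsection{Cogeneration}

\begin{proposition}\label{prop:cogen}
For every noncritical $k\in\Q$ and every $\lambda\in P_+$, \textup{(C1)} implies \textup{(C2)}.
\end{proposition}

\begin{proof}
\emph{Three lattices.} By Nakayama's lemma, the graded pieces of $Z_\ell$ and $Z_\ell^\vee$ are finitely generated over $R\otimes U(\fm)$. The same then holds for $Z_\ell\cap Z_\ell^\vee$. For such modules, each graded piece of $H^\bullet$ is finitely generated over $R$. This follows from the spectral sequence in Lemma~\ref{lem:free} and the induction in Proposition~\ref{prop:exact}.

Modulo $\epsilon$, the cohomology of these three modules lies in degree $-\ell$. So by Nakayama's lemma the same holds over $R$. Moreover $\sH$ has free pieces and commutes with reduction modulo $\epsilon$.

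Lemma~\ref{lem:twist} transfers these statements from $Z_\ell$ to $Z_0$. The cohomology of $Z_0^\vee/Z_0$ lies in degree zero and has pieces of finite length, so they pass on to $Z_0^\vee$. We obtain three $\W$-stable lattices in one graded $K$-vector space:
\[
\Lambda=H(Z_0)=\sH(Z_\ell),\qquad\Lambda_1=H(Z_0^\vee),\qquad\Lambda_2=\sH(Z_\ell^\vee).
\]
Here $\Lambda_1/\epsilon\Lambda_1=H(\V_\lambda^\vee)$ and $\Lambda_2/\epsilon\Lambda_2=\sH(Y^\vee)$, where $Y=Z_\ell/\epsilon Z_\ell$.

Define the index of a lattice $\Lambda'$ as
\[
\ch\bigl(\Lambda'/(\Lambda\cap\Lambda')\bigr)-\ch\bigl(\Lambda/(\Lambda\cap\Lambda')\bigr).
\]
By exactness, $\Lambda_1$ has index $\ch H(Z_0^\vee/Z_0)$ and $\Lambda_2$ has index $\mathsf e(D(Z_\ell))$. These agree by Proposition~\ref{prop:det}. In degree $d_\lambda$ the lattices have rank one, so there $\Lambda_1$ and $\Lambda_2$ coincide.

\emph{The reduction of $\Lambda_2$ is cogenerated in degree $d_\lambda$.} Let $Y_1\subset Y$ be generated by the lowest piece. By (C1), $\sH(Y/Y_1)=0$. The dual $(Y/Y_1)^\vee$ has the same character, so $\sH$ kills it too. Hence $\sH(Y^\vee)\cong\sH(Y_1^\vee)$. The module $Y_1^\vee$ embeds in the module coinduced from its lowest piece, and Lemma~\ref{lem:free} gives the claim.

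\emph{The lattices $\Lambda_1$ and $\Lambda_2$ are equal.} Suppose a homogeneous $v\in\Lambda_1$ does not lie in $\Lambda_2$. Choose $n\ge1$ with $\epsilon^nv\in\Lambda_2\setminus\epsilon\Lambda_2$. Some product $u$ of lowering modes sends $\epsilon^nv$ to a generator of $(\Lambda_2)_{d_\lambda}$. Then $uv$ lies in $(\Lambda_1)_{d_\lambda}$ but not in $(\Lambda_2)_{d_\lambda}$, a contradiction.

So $\Lambda_1\subset\Lambda_2$, and equality of the indices gives $\Lambda_1=\Lambda_2$. Reducing modulo $\epsilon$ proves (C2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(B)}]
If $0<\kappa<1$, let $\mathcal S$ be the class of $0$, and apply Propositions~\ref{prop:casimir} and~\ref{prop:cogen}. If $\kappa<0$ or $\kappa=1$, then $V^k(\g)$ is simple \cite{GK}, and we may take $\mathcal S=\{0\}$. Conditions (C1) and (C3) hold because $\W$ is generated by its vacuum. Proposition~\ref{prop:cogen} gives (C2).
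\end{proof}

\section{Explicit presentations}\label{sec:app}

\subsection{Admissible levels}

Let $h$ be the Coxeter number and $\theta_s$ the highest short root.

\begin{corollary}\label{cor:adm}
Let $k$ be admissible, with $\kappa=p/q$ in lowest terms. Let $f$ be any nilpotent element with $H(L_k(\g))\ne0$. Then the maximal ideal of $\W^k(\g,f)$ is generated by one singular vector, of conformal weight
\[
\begin{cases}(p-h^\vee+1)\bigl(q-\theta(x)\bigr),&\gcd(q,r^\vee)=1,\\ (p-h+1)\bigl(q/r^\vee-\theta_s(x)\bigr),&\gcd(q,r^\vee)>1.\end{cases}
\]
\end{corollary}

\begin{proof}
By \cite{A15a}, the reduction is nonzero exactly when $(\ad f)^{2q}=0$ in the first case, and exactly when $f^{2q/r^\vee}$ kills $L_\g(\theta_s)$ in the second. These conditions say that $\theta(x)<q$ and $\theta_s(x)<q/r^\vee$, respectively. In the second case also $\theta(x)\le2\theta_s(x)<q$. So $2mk/(\beta|\beta)\notin\Z$ whenever $0<m\le\beta(x)$, and $(f,k)$ is nonresonant.

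By \cite{KW88}, $N_k$ is a quotient of $\V_\mu$, with $\mu=(p-h^\vee+1)\theta$ or $\mu=(p-h+1)\theta_s$, respectively. Any nonzero vector of $E_\mu$ therefore generates $H(N_k)$, and $d_\mu$ is the stated number.
\end{proof}

The corollary applies to all exceptional $W$-algebras in the sense of \cite{AvE}. For the $(p,q)$ minimal model of $W_N$ it gives the expected weight $(p-N+1)(q-N+1)$.

\subsection{Principal $W$-algebras}

Write $\W^k(\g)$ for the principal $W$-algebra. Feigin--Frenkel duality says that $\W^k(\g)\cong\W^{k'}({}^L\g)$ whenever $r^\vee\kappa\kappa'=1$. See \cite{FF} for generic levels and the appendix of \cite{AFO} for all levels.

\begin{corollary}\label{cor:principal}
Let $\g$ be simply laced and $\kappa\neq0$. If $\kappa\notin\Q_{>0}$, then $\W^k(\g)$ is simple. Otherwise write $\{\kappa,1/\kappa\}=\{p/q,\,q/p\}$ with $p\le q$ coprime, and put $k^\flat=-h+p/q$. Then the ideal lattice of $\W^k(\g)$ is isomorphic to that of $V^{k^\flat}(\g)$. The maximal ideal is generated by $n$ vectors, of conformal weights
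\[
\frac q{2p}\,(\mu_i|\mu_i+2\rho)-\hgt\mu_i\qquad(1\le i\le n),
\]
where the $\mu_i$ are the weights in \eqref{eq:JSW} at level $k^\flat$.
\end{corollary}

\begin{proof}
Apply duality and Theorem~\ref{thm:main}(B). For the first statement, recall that $V^k(\g)$ is simple when $\kappa\notin\Q_{\geq0}$ \cite{GK}.
\end{proof}

By \cite[Theorem 3.6]{JSW}, the weights $\mu_i$ depend only on $p$.

If $\g$ is not simply laced, case (A) applies to $\W^k(\g)$ or to its dual unless $\kappa=a/b$ with integers $|a|,|b|\le r^\vee(h-1)$. This leaves finitely many levels.

\begin{example}[The Arakawa--Moreau numerators]
Let $\g=E_6,E_7,E_8$, and put $c=8,13,23$, respectively. Let $\vartheta$ be the highest root orthogonal to $\theta$, so that $\hgt(\theta+\vartheta)=2c$. Let $\kappa=p/q$ with $c<p<h$.

For $q=1$, the ideal $N_k$ is generated by one singular vector of weight $\mu=(p-c)(\theta+\vartheta)$ \cite{AM,Jin}. By \cite{JSW} the same holds for every $q$ prime to $p$, with $h_\mu=2(p-c)q$. Whenever (A) or (B) holds, the maximal ideal of $\W^k(\g,f)$ is therefore generated by one singular vector, of conformal weight
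\[
(p-c)\bigl(2q-(\theta+\vartheta)(x)\bigr).
\]
For minimal $f$ and $q=1$ this is $p-c$, the weight of the current power found in \cite{Jin}. For principal $f$ and $q>p$ it is $2(p-c)(q-c)$.

Take $\g=E_8$ and $(p,q)=(24,25)$. Both this level and its dual are resonant, and the central charge is $-22/5$. The generator has weight $4$, so it lies in the Virasoro subalgebra. Thus the Lee--Yang null vector alone generates the maximal ideal of $\W^k(E_8)$.
\end{example}

\end{document}
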